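# Computing homotopy equivalences between simply connected spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** A basic task of algebraic topology is to tell whether two spaces have the same homotopy type. For arbitrary finite simplicial complexes this is undecidable. For simply connected ones it is decidable, by a theorem of Nabutovsky and Weinberger. Their procedure rests on the algorithms of Grunewald and Segal for arithmetic groups, and it comes with no bound on the running time.

We give an algorithm that, in every fixed dimension, decides homotopy equivalence of simply connected complexes in exponential time and computes the map that an equivalence induces on homology. For a 1-reduced target, it also produces the equivalence as a simplicial map on a subdivision, in doubly exponential time. Both bounds are optimal for these outputs, already in dimension four.

The main ingredient is an exponential-time algorithm for the equivalence of integer tensors under $GL_n(\mathbb Z)$, with $n$ part of the input. We also show how to turn any map into a Postnikov stage of a 1-reduced space into an explicit map into the space itself.

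## 1 Introduction

Homology groups, cohomology rings and homotopy groups all serve to distinguish spaces up to *homotopy equivalence*. For simply connected spaces and in fixed dimension, these invariants can be computed in polynomial time; for homotopy groups this is a theorem of Čadek et al. [7]. They do not determine the homotopy type, however. Even comparing two cohomology rings is a nontrivial problem about integer matrices.

We study the question itself: given finite simplicial complexes or simplicial sets $X$ and $Y$, are they homotopy equivalent, and if so, by which map?

Without an assumption on the fundamental group, no algorithm exists. Brown [5] gave one for simply connected complexes with finite reduced homology. Nabutovsky and Weinberger [23] proved decidability for all simply connected complexes, by combining Sullivan's minimal models [25] with the solution of the orbit problem for arithmetic groups by Grunewald and Segal [13]. To our knowledge, no bound on the running time by a tower of exponentials of fixed height was known, even for 4-dimensional complexes. The related problem of extending a map into a simply connected space is undecidable in that dimension [8].

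### 1.1 Our Results: Deciding and Constructing Equivalences

The *size* of a finite simplicial set is its number of nondegenerate simplices. We use two explicit descriptions of a map $X\to Y$.

- A simplicial map $\mathrm{Sd}^jX\to Y$ from an iterated barycentric subdivision.
- A simplicial map $X\to Y'$, where $Y'$ is an *expansion* of $Y$. This means that $Y'$ arises from $Y$ by a given sequence of attachments of simplices along horns, so that $Y'$ collapses onto $Y$.

**Theorem A.** *Fix $d\ge2$. Let $X,Y$ be finite simply connected simplicial sets or complexes of dimension at most $d$ and total size $N$.*

1. *One can decide in time $2^{\mathrm{poly}(N)}$ whether $X\simeq Y$ and, if so, compute the isomorphism $H_*(X)\to H_*(Y)$ induced by some homotopy equivalence $f$.*

*If $Y$ is 1-reduced, one can also compute*

2. *an expansion $Y'$ of $Y$ and a simplicial map $X\to Y'$ representing $f$, in time $2^{\mathrm{poly}(N)}$;*
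3. *a simplicial map $\mathrm{Sd}^jX\to Y$ representing $f$, in time $2^{2^{\mathrm{poly}(N)}}$.*

*For simply connected simplicial complexes of unrestricted dimension, homotopy equivalence is decidable in time $2^{2^{\mathrm{poly}(N)}}$.*

Part 1 needs no certificate of simple connectivity. Up to the polynomial, none of the three outputs can be produced faster.

**Theorem B.** *For every $k\ge2$ there are homotopy equivalent 1-reduced simplicial sets $X_k,Y_k$ of dimension 4 and size $O(k)$, with distinguished bases of $H^2\cong\mathbb Z^2$, such that the matrix induced on $H^2$ by any homotopy equivalence $X_k\to Y_k$ has an entry with at least $2^{k-1}$ binary digits.*

*An expansion of $Y_k$ that receives a simplicial homotopy equivalence from $X_k$ has size $2^{\Omega(k)}$. A subdivision of $X_k$ that admits a simplicial homotopy equivalence to $Y_k$ has size $2^{2^{\Omega(k)}}$.*

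The core of Theorem A is arithmetic. A *tensor system* is a finite list of tensors over $\mathbb Z^n$, of arbitrary variance, with all entries written out in binary. Two systems $T,T'$ are *equivalent* if $\gamma T'=T$ for some $\gamma\in GL_n(\mathbb Z)$.

**Theorem C.** *Fix a bound on the order of the tensors. Given two tensor systems of total bit-size $s\ge n$, one can decide in time $2^{\mathrm{poly}(s)}$ whether they are equivalent, and find an equivalence if they are.*

The rank $n$ is part of the input. Thus isomorphism of rings with additive group $\mathbb Z^n$, equivalence of integral forms of fixed degree, and simultaneous conjugacy under $GL_n(\mathbb Z)$ all belong to EXPTIME.

The passage to explicit maps works for arbitrary homotopy classes.

**Theorem D.** *Fix $d\ge2$. Let $Y$ be a finite 1-reduced simplicial set, and let $P_d$ be its Postnikov stage as constructed in [7]. Given a finite $X$ of dimension at most $d$ and a simplicial map $X\to P_d$, the corresponding class in $[X,Y]$ can be represented by a simplicial map into an expansion of $Y$ in polynomial time, and by a simplicial map $\mathrm{Sd}^jX\to Y$ in exponential time.*

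### 1.2 Related and Future Work

**Homotopy types and arithmetic groups.** Sullivan [25] and Wilkerson [26] showed that the group of self-equivalences of a finite simply connected complex is commensurable with an arithmetic group. Wilkerson worked with nilpotent quotients of Kan's loop group, and we take this idea from him. We add a stabilization of controlled size, which turns homotopy equivalence into isomorphism over $\mathbb Z$. Torsion then needs no separate treatment. For other decidability results that use rational homotopy theory, see Manin [19].

**Effective reduction theory.** The use of self-adjoint subgroups to control reduced bases goes back to Borel and Harish-Chandra [4]. Quantitative results include search bounds for quadratic forms by Li and Margulis [17], the reduction theory of Daw and Orr [10], and the diameter bounds of Mohammadi, Salehi Golsefidy and Thilmany [21]. These concern particular classes of groups, or have constants that depend on the ambient group. Theorem C needs arbitrary stabilizers and bounds that are uniform in $n$.

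**Explicit maps.** Filakovský, Franek, Wagner and Zhechev [11], building on Berger [2], represent generators of $\pi_d(Y)$ by simplicial maps in exponential time, and show that this is optimal. They propose doing the same for the classes in $[X,Y]$ that [6] computes as maps into a Postnikov stage. Theorem D does this for 1-reduced $Y$. Maps into expansions are close to the maps into Kan completions used by Romero and Sergeraert [24].

**Open problems.** Theorem B bounds the size of the output. It does not show that the decision problem needs exponential time, and we do not know whether that problem is in PSPACE. We also leave open a bound for the homeomorphism problem for simply connected manifolds, which is treated in [23].

### 1.3 Structure of the Paper

Section 2 outlines the algorithm and Section 3 collects the results we quote. Section 4 derives Theorem A from Theorem C and three further statements. Section 5 proves Theorem B. The remaining sections contain the technical proofs: the reduction to tensors (Section 6), Theorem C (Section 7), and the construction of explicit maps (Section 8).

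## 2 Outline of the Algorithm

**The three stages.**

1. We replace $X$ and $Y$ by their loop groups, add a known number of contractible free factors, and pass to nilpotent quotients. The spaces are homotopy equivalent exactly when the resulting simplicial groups are isomorphic. Truncated group rings express this as an equivalence of tensor systems $T,T'$ of polynomial size.

2. We solve $gT'=T$ over the reals, finding one point in each component of the solution set. A component contains an integer point exactly when the lattice $g\mathbb Z^n$ can be deformed to $\mathbb Z^n$ by real symmetries of $T$. We show that, after one explicit correction, the deformation can be chosen so that no lattice along it is very degenerate. In reduced bases of these lattices, $T$ has polynomial bit-size. The deformation therefore becomes a path in a graph of exponential size, which we search.

3. An equivalence of tensors gives a map from $X$ to an infinite simplicial set approximating $Y$. We push this map into an expansion of $Y$, one skeleton at a time.

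**Our contributions.** The main new step is the deformation in stage 2. It rests on a polynomial version of Mostow's theorem on self-adjoint groups (Lemma 7.2) and on a formula that moves a degenerate lattice back to a nondegenerate one within its orbit (Lemma 7.3).

## 3 Definitions and Preliminaries

### 3.1 Simplicial Sets and Polynomial-Time Homology

We follow [12], use normalized chains, and regard a simplicial complex as a simplicial set by ordering its vertices. A simplicial set is *$k$-reduced* if it has a single simplex in each dimension up to $k$. A map is *$m$-connected* if it is bijective on $\pi_i$ for $i<m$ and surjective on $\pi_m$. Linear algebra over $\mathbb Z$ and $\mathbb Q$ is done in polynomial time throughout.

**Subdivision.** Let $\mathrm{Ex}$ be the right adjoint of $\mathrm{Sd}$. Every horn in $\mathrm{Ex}\,Y$ has a filler in $\mathrm{Ex}^2Y$, given by an explicit natural formula [12, Lemma III.4.7].

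**Polynomial-time homology.** Consider a possibly infinite simplicial set $P$ that depends on the input, with encoded simplices and polynomial-time face and degeneracy operators. It has *polynomial-time homology* if polynomial-time reductions connect $C_*(P)$ to a complex of finitely generated free groups that can be written down in polynomial time. The polynomials may depend on the degree; see [7]. In particular, the two complexes are chain homotopy equivalent by polynomial-time maps and homotopies. We use two results of [7].

- **(P1)** For fixed $d$ and finite simply connected $Y$, the Postnikov stage $P_d$ is 1-reduced and has polynomial-time homology. The $(d+1)$-connected map $Y\to P_d$ is polynomial-time.
- **(P2)** (Corollary 3.18.) Let $P$ have polynomial-time homology, and let $\kappa$ be a polynomial-time $(m+1)$-cocycle on $P$ with values in a given finitely generated abelian group $\pi$, where $m\geq 2$ is fixed. Then the pullback of $\delta\colon E(\pi,m)\to K(\pi,m+1)$ along $\kappa$ has polynomial-time homology.

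### 3.2 Loop Groups

The *Moore complex* of a simplicial group $G$ is $\mathcal N_kG=\bigcap_{i>0}\ker d_i$, with differential $d_0$. Its homology is $\pi_*G$. We call $G$ *free* if the groups $G_k$ have free bases closed under degeneracies. We write $\Gamma_rG$ for the lower central series, $GX$ for Kan's loop group of a 0-reduced $X$, and $\overline W$ for the right adjoint of $X\mapsto GX$. The first two facts below are classical [14], [12, Ch. V].

- **(G1)** $GX$ is free, with one nondegenerate generator of dimension $k$ for each nondegenerate $(k+1)$-simplex of $X$. The map $X\to\overline WGX$ is a weak equivalence. Every pointed homotopy class $X\to Y$ is represented by a homomorphism $GX\to GY$. Its abelianization induces the map on homology, under $\pi_k(GX^{\rm ab})\cong H_{k+1}(X)$.
- **(G2)** Surjections of simplicial groups are surjective on Moore complexes. Homomorphisms from a free simplicial group lift along surjective weak equivalences. A weak equivalence between free simplicial groups is a simplicial homotopy equivalence, so it remains one after a functor on groups is applied in each dimension.
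- **(G3)** (Curtis [9].) If $G$ is free and connected and $r>2^d$, then $\pi_i(\Gamma_rG)=0$ for $i\le d$.

### 3.3 Lattices and Real Algebraic Sets

Fix an inner product on $\mathbb R^n$. We call a lattice basis *reduced* if its Gram–Schmidt lengths satisfy $a_{i+1}>a_i/2$ and its Gram–Schmidt coefficients have absolute value less than 1. This is an open condition. The LLL algorithm [16] achieves it with room to spare, giving the constants $1/\sqrt2$ and $1/2$.

The *profile* of the basis is the self-adjoint operator $\mu$ that equals $\mathrm{diag}(\log a_1,\dots,\log a_n)$ in the orthonormal Gram–Schmidt frame. In this frame, the matrix of a reduced basis is

$$e^{\mu}u=u'e^{\mu}, \tag{1}$$

where $u,u'$ are upper unitriangular, and they and their inverses have entries bounded by $2^{O(n)}$. Hence the successive minima satisfy $|\log\lambda_i-\log a_i|=O(n)$.

We also use the following sampling theorem [1, Ch. 13].

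- **(R)** Given a system of real polynomial equations and inequalities of bounded degree and total size $s$, one can compute, in time $2^{\mathrm{poly}(s)}$, a finite set meeting every connected component of the solution set. The coordinates are algebraic numbers of degree and bit-size $2^{\mathrm{poly}(s)}$.

These coordinates are bounded by $2^{2^{\mathrm{poly}(s)}}$, and $2^{\mathrm{poly}(s)}$ digits of them can be computed in time $2^{\mathrm{poly}(s)}$.

## 4 Proof of Theorem A

Put $c=2^d$, and write $\widehat G=G/\Gamma_{c+1}G$ for a group or simplicial group $G$. For 0-reduced simply connected $Y$, let $Q=\widehat{GY}$. Elements of $Q$ are encoded by their Magnus expansions (Section 6). Besides Theorem C, we need the following three statements.

**Lemma 4.1.** *Let $X,Y$ be 0-reduced and as in Theorem A. In time $(2^dN)^{O(c)}$ one can either conclude that $X\not\simeq Y$, or construct two tensor systems of order at most 3 with these properties.*

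*(a) If $X\simeq Y$, the systems are equivalent.*

*(b) From an equivalence one can compute, in polynomial time, a homomorphism $GX\to Q$ whose abelianization is a weak equivalence.*

**Lemma 4.2.** *For fixed $d$ and finite 1-reduced $Y$ of dimension at most $d$, the simplicial set $\overline WQ$ is 1-reduced and has polynomial-time homology.*

**Theorem D.1.** *Fix $d$. Let $\varphi\colon Y\to P$ be a polynomial-time $d$-connected map of 1-reduced simplicial sets, where $Y$ is finite and $P$ has polynomial-time homology. Given a finite $X$ of dimension at most $d$ and a simplicial map $X\to P$, one can compute a lift through $\varphi$ up to homotopy. It is obtained as a simplicial map into an expansion of $Y$ in polynomial time, and as a simplicial map $\mathrm{Sd}^jX\to Y$ in exponential time.*

Theorem D follows from Theorem D.1 and (P1).

*Proof of Theorem A.* The algorithm has four steps.

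1. Contract spanning trees, so that $X$ and $Y$ become 0-reduced.

2. Construct the tensor systems of Lemma 4.1 and apply Theorem C. If no equivalence exists, then $X\not\simeq Y$. Otherwise we obtain a homomorphism $\bar f\colon GX\to Q$ of bit-size $2^{\mathrm{poly}(N)}$.

3. Output the map on homology given by $\bar f^{\rm ab}$. To see that this is correct, note that the kernel of $GY\to Q$ is $d$-connected by (G3), while the generators of $GX$ have dimension less than $d$. So $\bar f$ lifts to $GX\to GY$. The lift has the same abelianization as $\bar f$. By (G1) and Whitehead's theorem, it represents a homotopy equivalence $f$.

4. If $Y$ is 1-reduced, apply Theorem D.1 to the adjoint $X\to\overline WQ$ of $\bar f$, precomposed with the contraction from step 1. The hypotheses hold by Lemma 4.2, because the canonical map $Y\to\overline WQ$ is polynomial-time and, by (G3), $(d+1)$-connected. The lift is unique up to homotopy, so it represents $f$.

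The input of step 4 has size $2^{\mathrm{poly}(N)}$, which gives parts 2 and 3. Finally, a simplicial complex of dimension $d$ has at least $2^d$ simplices. So for complexes of unrestricted dimension, the tensor systems have size $2^{\mathrm{poly}(N)}$. Their order is still at most 3, and the last assertion follows. ∎

## 5 Proof of Theorem B

The examples come from Pell equations whose smallest solutions are very large, as in Lagarias [15].

**The lattices.** Equip $\mathcal O=\mathbb Z[\sqrt2]$ with the norm form $a+b\sqrt2\mapsto a^2-2b^2$. Its units are $\pm\varepsilon^j$, where $\varepsilon=1+\sqrt2$. Write $\varepsilon^j=a_j+b_j\sqrt2$. Then $a_j$ is odd, $|a_j|\ge2^{|j|-1}$, $b_j$ is odd for odd $j$, and $b_{2j}=2a_jb_j$. Hence $b_j$ and $j$ have the same 2-adic valuation. Set

$$\Lambda=\mathbb Z+2^k\mathcal O=\langle1,\ 2^k\sqrt2\rangle,\qquad \Lambda'=\varepsilon^{2^{k-1}}\Lambda=\langle1+2^{k-1}\sqrt2,\ 2^k\sqrt2\rangle .$$

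These lattices are isometric, and their Gram matrices in the displayed bases have $O(k)$ bits.

Any isomorphism $\Lambda\to\Lambda'$ that preserves the form up to sign sends 1 to a unit $\pm\varepsilon^j\in\Lambda'$. Membership in $\Lambda'$ forces $b_j\equiv2^{k-1}\pmod{2^k}$, so $|j|\ge2^{k-1}$. The first coordinate of this unit is $\pm a_j$, which has at least $2^{k-1}$ binary digits.

**The spaces.** The group $\pi_3(S^2\vee S^2)$ is isomorphic to the group of symmetric integer $2\times2$ matrices, compatibly with the action of $GL_2(\mathbb Z)$. The matrix of a class is the cup product form of the space obtained by attaching a 4-cell along it [20, Ch. V, §1].

Start with the model of $S^2\vee S^2$ that has two triangles. Take a fixed 1-reduced expansion in which the three generators of $\pi_3$ and their negatives are represented by 3-simplices with trivial boundary. One horn attachment produces the sum of two such simplices. By repeated doubling, $O(k)$ attachments produce any matrix with $O(k)$ bits. Attach a 4-simplex along the result.

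Let $Y_k$ and $X_k$ be the spaces obtained in this way from $\Lambda$ and $\Lambda'$. They are homotopy equivalent because the forms are isometric. Every equivalence $f\colon X_k\to Y_k$ induces an isomorphism $f^*\colon\Lambda\to\Lambda'$ that preserves the form up to sign. This proves the first assertion.

The large entry is the value of $f^*y$ on the first sphere of $X_k$, where $y$ is the first basis class of $H^2(Y_k)$. A 2-cocycle extends over a horn attachment with its largest absolute value at most tripled. So after $m$ further attachments to $Y_k$, the class $y$ has a representative bounded by $3^{m+O(k)}$. The first sphere of $X_k$ is a single triangle, which gives $m=2^{\Omega(k)}$. If instead $m=0$ and the sphere is subdivided into $t$ triangles, then $t\cdot3^{O(k)}\ge2^{2^{k-1}-1}$. ∎

## 6 From Homotopy Types to Tensors

This section proves Lemma 4.1.

**Stabilization.** For $k\ge1$, let $D^k$ be the free simplicial group on the pointed simplicial set $\Delta^k/\Lambda^k_0$. Homomorphisms $D^k\to G$ correspond to elements of $\mathcal N_kG$. The inclusion $G\to G*D^k$ is a weak equivalence. The Moore complex of $(D^k)^{\rm ab}$ is $\mathbb Z\xrightarrow{=}\mathbb Z$ in degrees $k$ and $k-1$.

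Let $D$ be the free product of one copy of $D^k$ for each nondegenerate $(k+1)$-simplex of $Y$, for $1\le k\le d-1$. Put $A=GX*D$. There is at most one free product $D'$ of copies of $D^1,\dots,D^{d-1}$ such that $B=GY*D'$ has as many nondegenerate generators as $A$ in every dimension. Indeed, the counts in dimensions $0,1,\dots$ successively determine the numbers of copies of $D^1,D^2,\dots$.

**Lemma 6.1.** *If $X\simeq Y$, then $D'$ exists and $\widehat A\cong\widehat B$.*

*Proof.* Choose a weak equivalence $GX\to GY$. For $k\ge1$, lift a basis of $\mathcal N_k(GY^{\rm ab})$ to $\mathcal N_kGY$. These lifts extend the weak equivalence to a weak equivalence $p\colon A\to GY$.

The chain map $\mathcal N(p^{\rm ab})$ is onto in positive degrees by construction. It is then onto in degree 0, because $H_1(Y)=0$. A homomorphism of nilpotent groups is onto if its abelianization is. By (G2), $\hat p\colon\widehat A\to Q$ is thus a surjective weak equivalence, and $GY\to Q$ lifts to a homomorphism $GY\to\widehat A$.

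This lift splits $\mathcal N(A^{\rm ab})$ as the direct sum of $\mathcal N(GY^{\rm ab})$ and $\ker\mathcal N(p^{\rm ab})$. The kernel is an acyclic complex of finitely generated free groups in degrees $0,\dots,d-1$. It is therefore a direct sum of complexes $\mathbb Z\xrightarrow{=}\mathbb Z$. Lift the top generator of each summand to $\mathcal N\widehat A$.

We obtain a free product $D'$ and a homomorphism $GY*D'\to\widehat A$ whose abelianization is an isomorphism. In each dimension, the induced map $\widehat B\to\widehat A$ is a surjection between free nilpotent groups of the same class and the same finite rank. Such a surjection is an isomorphism. ∎

**Linearization.** For a group $F$, put $R(F)=\mathbb Z[F]/I^{c+1}$, where $I$ is the augmentation ideal. This ring depends functorially on $\widehat F$.

Let $F$ be free on $g_1,\dots,g_r$. Then $R(F)$ has as a basis the noncommutative monomials of degree at most $c$ in the elements $g_i-1$. Likewise, $R(F\times F)$ has as a basis the pairs of monomials of total degree at most $c$. Let $\iota_1,\iota_2,\Delta\colon R(F)\to R(F\times F)$ be induced by the two inclusions and the diagonal.

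**Lemma 6.2.** *The Magnus expansion $\widehat F\to R(F)$ is an isomorphism onto the group of units $g$ with $\Delta g=\iota_1(g)\iota_2(g)$.*

*Proof.* This is standard. By the theorems of Magnus and Witt [18, Ch. 5], the map is injective. It identifies $\Gamma_jF/\Gamma_{j+1}F$ with the integral Lie elements of degree $j$, and these form a direct summand of the homogeneous polynomials of degree $j$.

A unit satisfying the equation has constant term 1. Write it as $1+g_j+\cdots$ with $g_j$ homogeneous of lowest positive degree $j$. The degree $j$ part of the equation says that $g_j$ is primitive. By Friedrichs' criterion it is a Lie element over $\mathbb Q$, and hence over $\mathbb Z$. Divide by an element of $\Gamma_jF$ with this leading term, and continue by induction on $j$. ∎

*Proof of Lemma 4.1.* If $D'$ does not exist, then $X\not\simeq Y$. Otherwise, form the ring

$$\bigoplus_{k=0}^{d-1}R(A_k)\oplus R(A_k\times A_k).$$

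Its rank is $(2^dN)^{O(c)}$. The first tensor system consists of its multiplication, the projections to the summands, the maps $\iota_1,\iota_2,\Delta$, and the face and degeneracy maps between the rings $R(A_k)$. The second system is formed in the same way from $B$. All entries are computed by multiplying truncated polynomials. Lemma 6.1 gives (a).

By Lemma 6.2, an equivalence restricts to isomorphisms $\widehat A_k\to\widehat B_k$ for $k\le d-1$ that commute with faces and degeneracies. Compose them with $GX\to\widehat A$ and with the map $\widehat B\to Q$ that kills $D'$. The free simplicial group $GX$ has no nondegenerate generators above dimension $d-1$, so the composite extends uniquely to a homomorphism $GX\to Q$.

The Moore complexes of all four abelianizations vanish above degree $d-1$. On them, our map is a composite of a quasi-isomorphism, an isomorphism and a quasi-isomorphism. This gives (b). ∎

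## 7 Equivalence of Integer Tensors

This section proves Theorem C. We call a number or matrix *small* if it is bounded by $s^{O(1)}$, and *moderate* if it is bounded by $2^{s^{O(1)}}$. The exponents depend only on the order of the tensors, and we increase them finitely many times.

A matrix is *well conditioned* if it and its inverse are moderate. A lattice is *thick* if it has a well-conditioned basis. By (1), a lattice is thick exactly when $\log\lambda_1$ and $\log\lambda_n$ are small, and then all its reduced bases are well conditioned.

### 7.1 The Stabilizer

Let $H\subset GL_n$ be the stabilizer of $T$, and let $H^+$ be the identity component of $H(\mathbb R)$. Its Lie algebra $\mathfrak h$ is defined by linear equations with coefficients from $T$.

Let $J$ be the radical of the unital associative algebra generated by $\mathfrak h$. It is the kernel of the trace form $\operatorname{tr}(xy)$ on that algebra. So the rational flag $\mathbb R^n\supset J\mathbb R^n\supset J^2\mathbb R^n\supset\cdots$ can be computed in polynomial time. We compute the analogous flag for $T'$. Any real $g$ with $gT'=T$ takes the second flag to the first.

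After integer changes of basis of polynomial bit-size, both flags are standard coordinate flags. If they differ, we reject. Otherwise every such $g$, and every element of $H$, is block triangular. We denote the block diagonal part of $g$ by $\bar g$.

The image $L$ of the algebraic identity component of $H$ under $g\mapsto\bar g$ acts completely reducibly, because $J$ acts as zero on the quotients of the flag. So $L$ is a reductive $\mathbb Q$-group. We use the following notation.

- $\mathfrak l=\mathfrak s\oplus\mathfrak t$ is the real Lie algebra of $L$, with $\mathfrak s$ semisimple and $\mathfrak t$ central.
- $\mathfrak c$ is the algebra of all matrices commuting with $\mathfrak l$, and $\mathfrak z\supset\mathfrak t$ is its center.
- $\sigma\colon\mathfrak l\to\mathfrak h$ is a rational linear section of $x\mapsto\bar x$.

All these data are computable in polynomial time. In particular, the subspaces have bases of moderate integer matrices.

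Call an inner product *adapted* if $\mathfrak l$ is closed under taking adjoints. Then so are $\mathfrak s$, $\mathfrak c$ and $\mathfrak z$. Adapted inner products exist by Mostow's theorem, which states that a completely reducible real algebraic matrix group is self-adjoint for some inner product [22].

It follows that the trace form is nondegenerate on each $W\in\{\mathfrak l,\mathfrak s,\mathfrak c,\mathfrak z\}$. Let $\Pi_W$ be the projection onto $W$ that is orthogonal for the trace form. It has three properties.

- Its matrix is rational, with moderate entries and a moderate common denominator.
- It commutes with conjugation by $L$.
- For every adapted inner product, it is the orthogonal projection in the Hilbert–Schmidt norm.

Note also that $\mathfrak s\perp\mathfrak c$, since $\mathfrak s$ is spanned by commutators of elements of $\mathfrak l$.

### 7.2 A Well-Conditioned Adapted Inner Product

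We first show that a matrix which almost normalizes $\mathfrak s$ and $\mathfrak z$ is close to one that does.

**Lemma 7.1.** *In the norms of any adapted inner product, every matrix $\xi$ satisfies*

$$\operatorname{dist}(\xi,\mathfrak s+\mathfrak c)\le n^{O(1)}\bigl(\|[\operatorname{ad}\xi,\Pi_{\mathfrak s}]\|+\|[\operatorname{ad}\xi,\Pi_{\mathfrak z}]\|\bigr).$$

*Proof.* Let $\epsilon$ be the sum in parentheses. Both commutators vanish for $\xi\in\mathfrak s+\mathfrak c$, so we may assume $\xi\perp\mathfrak s+\mathfrak c$. We complexify all spaces.

For $x\in\mathfrak s$, invariance of the trace form gives $[\xi,x]\perp\mathfrak s$. Hence $[\xi,x]=[\operatorname{ad}\xi,\Pi_{\mathfrak s}]x$ has norm at most $\epsilon\|x\|$.

Let $f_j$ be the primitive idempotents of $\mathfrak z$. They are orthogonal projections with sum 1. Since $[\xi,f_j]\perp\mathfrak z$, we likewise get $\|[\xi,f_j]\|\le\epsilon\sqrt n$. So $\xi'=\sum_jf_j\xi f_j$ is within $n^{O(1)}\epsilon$ of $\xi$. It commutes with $\mathfrak z$, is orthogonal to $\mathfrak c$, and still satisfies $\|[\xi',x]\|\le\epsilon\|x\|$ for $x\in\mathfrak s$.

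In the $\mathfrak s$-module of matrices commuting with $\mathfrak z$, the invariants are exactly $\mathfrak c$. Thus $\xi'$ lies in a sum of nontrivial irreducible submodules. For an orthonormal basis $x_i$ of $\mathfrak s$, the operator $\sum_i(\operatorname{ad}x_i)^*\operatorname{ad}x_i$ is the Casimir operator of the trace form. It is a scalar on each irreducible submodule.

We claim that this scalar is at least $n^{-3}$ on a nontrivial submodule. Choose a Cartan subalgebra whose coroots are self-adjoint. Some coroot $h$ has a nonzero integer eigenvalue on the submodule. By the representation theory of $\mathfrak{sl}_2$, the eigenvalues of $h$ on $\mathbb C^n$ have absolute value less than $n$, so $\|h\|^2\le n^3$. Taking $x_1=h/\|h\|$ proves the claim.

Therefore $n^{-3}\|\xi'\|^2\le\sum_i\|[x_i,\xi']\|^2\le n^2\epsilon^2$. ∎

**Lemma 7.2.** *There is an adapted inner product $q$ with a well-conditioned Gram matrix.*

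*Proof.* The adapted inner products form a nonempty closed subset of the symmetric space of all inner products. This subset is invariant under $\exp(\mathfrak s+\mathfrak c)$, which normalizes $\mathfrak l$. Let $q$ be a point of it nearest to the standard inner product $q_0$.

Write $q_0(v,w)=q(e^\xi v,e^\xi w)$ with $\xi$ self-adjoint for $q$. By the first variation formula, $\xi$ is orthogonal to the self-adjoint elements of $\mathfrak s+\mathfrak c$. Since this space is closed under adjoints, $\xi\perp\mathfrak s+\mathfrak c$.

Use a $q$-orthonormal eigenbasis of $\xi$. The matrix units $E_\alpha$ are eigenvectors of $\operatorname{ad}\xi$, with eigenvalues $\chi_\alpha$. For $q_0$ they are orthogonal and have norms $e^{\chi_\alpha}$. Let $\Pi$ be $\Pi_{\mathfrak s}$ or $\Pi_{\mathfrak z}$. Its matrix in the basis $E_\alpha$ is symmetric, its $q$-norm is at most 1, and its $q_0$-norm is at most some moderate $M\geq1$. Hence

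$$|\Pi_{\alpha\beta}|\le\min\bigl(1,\ Me^{-|\chi_\alpha-\chi_\beta|}\bigr).$$

The entries $(\chi_\alpha-\chi_\beta)\Pi_{\alpha\beta}$ of $[\operatorname{ad}\xi,\Pi]$ are thus bounded by $1+\log M$. By Lemma 7.1, $\xi$ is small. ∎

From now on, norms, reduced bases and profiles refer to such a $q$. This does not change the meaning of thickness.

### 7.3 Paths Through Thick Lattices

If $\mu$ is the profile of a reduced basis of $\Lambda$, then $e^{-\mu}\Lambda$ is thick by (1). However, $e^{-\mu}$ need not lie in $L$. The next lemma says that $\mu$ may be replaced by its projection to $\mathfrak l$.

**Lemma 7.3.** *Let $\Lambda=\bar h\mathbb Z^n$ with $h\in H^+$. There is a convex set $\Xi(\Lambda)\subset\mathfrak l$ such that*

*(a) $e^{-\xi}\Lambda$ is thick for every $\xi\in\Xi(\Lambda)$, with bounds independent of $h$;*

*(b) $\Pi_{\mathfrak l}\mu\in\Xi(\Lambda)$ for the profile $\mu$ of every reduced basis of $\Lambda$.*

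*Proof.* Fix a reduced basis $b=e^\mu u=u'e^\mu$ and work in its Gram–Schmidt frame. Write $\mu_i=\log a_i$. The matrix unit $E_\alpha=E_{ij}$ has *weight* $\chi_\alpha=\mu_i-\mu_j$.

**Step 1.** *There is a small $\rho>0$ such that*

$$\Pi_{\alpha\beta}=0\ \text{ if }|\chi_\alpha-\chi_\beta|>\rho,\qquad x_{ij}=0\ \text{ if }|\mu_i-\mu_j|>\rho, \tag{2}$$

*for all $\Pi\in\{\Pi_{\mathfrak l},\Pi_{\mathfrak s},\Pi_{\mathfrak z}\}$ and all $x\in\mathfrak c$.*

Let $\Pi'=\operatorname{Ad}(b)^{-1}\Pi\operatorname{Ad}(b)$ be the matrix of $\Pi$ in the lattice basis. Since $\Pi$ commutes with conjugation by $\bar h$, the entries of $\Pi'$ are rational with a moderate common denominator. From $b=u'e^\mu$ we see that $|\Pi'_{\alpha\beta}|$ is at most a moderate multiple of $e^{\chi_\beta-\chi_\alpha}$. So this entry vanishes once $\chi_\alpha-\chi_\beta$ exceeds a small bound. In other words, $\Pi'$ raises weights by at most a small amount.

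Now use $b=e^\mu u$. We have $\mu_i\le\mu_j+n$ for $i\le j$, so $\operatorname{Ad}(u^{\pm1})$ raises weights by at most $2n$. The operator $\operatorname{Ad}(e^{\pm\mu})$ preserves weights. Hence $\Pi$ also raises weights by at most a small amount. Its matrix is symmetric, so it lowers them by at most the same amount.

Each integer basis element of $\mathfrak c$ is moderate and maps $\Lambda$ into itself. The same argument gives $x_{ij}=0$ for $\mu_i-\mu_j>\rho$. This extends to all of $\mathfrak c$ by linearity. It also holds for $\mu_j-\mu_i>\rho$, because $\mathfrak c$ is closed under adjoints.

**Step 2.** *The set $\Xi(\Lambda)$.*

Cut $1,\dots,n$ into intervals at each $i$ with $\log(\lambda_{i+1}/\lambda_i)>\rho+Cn$, for a sufficiently large constant $C$. Then $|\mu_j-\mu_{j'}|>\rho$ for indices in different intervals.

At a cut, every lattice vector outside the span of the first $i$ basis vectors has length at least $\min_{j>i}a_j>\lambda_i$. So this span equals the span of all lattice vectors of length at most $\lambda_i$. We obtain a flag $W_1\subset W_2\subset\cdots$ that is rational for $\Lambda$ and independent of the reduced basis.

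Let $\nu$ act on $W_j\cap W_{j-1}^\perp$ as the scalar $\log\lambda_i$, where $i$ is the first index of the $j$-th interval. Then $\nu$ depends only on $\Lambda$, it commutes with $\mu$, and $\mu-\nu$ is small. For a small $\rho'$ to be determined, put

$$\Xi(\Lambda)=\{\xi\in\mathfrak l:\ [\xi,\nu]=0,\ \|\xi-\nu\|\le\rho'\}.$$

For $\xi$ in this set, $e^{-\xi}b=e^{\nu-\xi}e^{\mu-\nu}u$ is well conditioned. This proves (a).

The matrix $\mu$ has weight zero. By (2), $\Pi_{\mathfrak l}\mu$ involves only weights of absolute value at most $\rho$, so it commutes with $\nu$. For (b), it remains to show that $\operatorname{dist}(\nu,\mathfrak l)$ is small.

**Step 3.** *Reduction to the center.*

By (2), the commutators of $\operatorname{ad}\mu$ with $\Pi_{\mathfrak s}$ and $\Pi_{\mathfrak z}$ have entries bounded by $\rho$. By Lemma 7.1, $\mu$ is at a small distance from $\mathfrak s+\mathfrak c$, and so is $\nu$. It therefore suffices to show that $\zeta=\Pi_{\mathfrak c}\nu$ is at a small distance from $\mathfrak t$.

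By (2), $\nu$ commutes with $\mathfrak c$. The projection $\Pi_{\mathfrak c}$ commutes with left and right multiplication by $\mathfrak c$, so $\zeta\in\mathfrak z$.

The rational points of $\mathfrak z$ form a product of number fields $F_i$, with units $e_i$. Each $W_j/W_{j-1}$, with the rational structure given by $\Lambda$, is a module over this product. Hence an element $x\in F_i$ of field trace zero has trace zero on each of these quotients, and $\operatorname{tr}(\zeta x)=\operatorname{tr}(\nu x)=0$. Such elements span the orthogonal complement of the $e_i$ in $\mathfrak z$. Thus $\zeta$ is a real linear combination of the orthogonal projections $e_i$.

**Step 4.** *The coefficients of $\zeta$.*

For every integer matrix $x\in\mathfrak z$, the number $\operatorname{tr}(e_ix)$ is rational and is a sum of eigenvalues of $x$. So it is an integer. By Cramer's rule for the trace form on $\mathfrak z$, there is a moderate integer $m>0$ such that every $me_i$ is an integer matrix.

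Let $V_i=e_i\mathbb R^n$. The lattices $\mathbb Z^n$ and $e^{-\nu}\Lambda$ are thick, and $me_i$ maps each of them into itself. Their intersections with $V_i$ therefore contain moderate vectors spanning $V_i$, and their nonzero vectors have length at least the inverse of a moderate number. So both intersections have small logarithmic covolume. The matrix $e^{-\nu}\bar h$ maps the first onto the second. Consequently

$$\operatorname{tr}(\zeta e_i)-\log\det(\bar h|V_i)=\operatorname{tr}(\nu e_i)-\log\det(\bar h|V_i)\quad\text{is small.} \tag{3}$$

The central torus of $L$ is an almost direct product of a $\mathbb Q$-split torus and a $\mathbb Q$-anisotropic torus [3, §8.15]. The Lie algebra $\mathfrak t_0$ of the split torus lies in the span of the $e_i$, because its rational elements have rational eigenvalues. The $\mathbb Q$-characters $\det(\cdot|V_i)$ are trivial on the anisotropic torus and on the derived group of $L$.

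Since $\bar h$ is a product of exponentials, there is a $y\in\mathfrak t_0$ with $\operatorname{tr}(ye_i)=\log\det(\bar h|V_i)$ for all $i$. Both $\zeta$ and $y$ are combinations of the $e_i$, so (3) shows that $\zeta-y$ is small. This determines $\rho'$ and proves (b). ∎

**Lemma 7.4.** *Let $h\in H^+$, let $\mu$ be the profile of a reduced basis of $\bar h\mathbb Z^n$, and put $\eta=\sigma(\Pi_{\mathfrak l}\mu)$. There is a path $h_t$ in $H^+$ from $1$ to $e^{-\eta}h$ such that every $h_t\mathbb Z^n$ is thick.*

*Proof.* If $g$ is block triangular and $\bar g\mathbb Z^n$ is thick, then $g\mathbb Z^n$ is thick. Indeed, the lattice of each diagonal block is thick. Integer column operations make the diagonal blocks well conditioned and then reduce the other blocks modulo the diagonal ones. The result is a moderate matrix, and its inverse is moderate by Cramer's rule.

Choose any path $k_t$ in $H^+$ from 1 to $h$. A reduced basis of $\bar k_t\mathbb Z^n$, transported along the path, stays reduced for nearby times, and its profile varies continuously. By Lemma 7.3(b), convexity and a partition of unity, there is a continuous choice $\xi_t\in\Xi(\bar k_t\mathbb Z^n)$. We may arrange that $\xi_1=\Pi_{\mathfrak l}\mu$, and that $\xi_0$ is the projection of a profile of $\mathbb Z^n$ and hence small.

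Concatenate the path $e^{-t\sigma(\xi_0)}$ with the path $e^{-\sigma(\xi_t)}k_t$. The block diagonal parts give thick lattices, on the first path because $\xi_0$ is small and on the second by Lemma 7.3(a). ∎

### 7.4 The Algorithm

*Proof of Theorem C.* Let $M$ be a sufficiently large moderate number. Define a graph $\mathcal G$ whose vertices are the tensor systems of the given format with entries bounded by $M$. Join vertices $S$ and $\delta^{-1}S$ whenever $\delta\in GL_n(\mathbb Z)$ and the entries of $\delta^{\pm1}$ are bounded by $M$. This graph can be constructed in time $2^{\mathrm{poly}(s)}$.

1. Compute the data of Section 7.1. Use (R) to find $q$ as in Lemma 7.2, and a point $g$ in each component of $\{g\in GL_n(\mathbb R):gT'=T\}$. Both conditions have bounded degree if we write $q=a^{\mathsf T}a$ and add the inverse matrices as unknowns.

2. For each $g$, compute a reduced basis of $\bar g\mathbb Z^n$, its profile $\mu$, and $\eta=\sigma(\Pi_{\mathfrak l}\mu)$.

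3. Compute $\beta\in GL_n(\mathbb Z)$ such that $e^{-\eta}g\beta$ is a reduced basis.

4. If $\beta^{-1}T'$ is a vertex of $\mathcal G$ connected to $T$, multiply the matrices along a shortest path. This gives $\delta$ with $\delta^{-1}T=\beta^{-1}T'$. Output $\delta\beta^{-1}$. If this fails for every $g$, reject.

**Correctness.** Any output is an equivalence. Conversely, suppose $\gamma T'=T$ with $\gamma\in GL_n(\mathbb Z)$. One of the sample points has the form $g=h\gamma$ with $h\in H^+$. Since $\gamma$ is block triangular, $\bar g\mathbb Z^n=\bar h\mathbb Z^n$. So Lemma 7.4 gives a path from 1 to $e^{-\eta}h$ through thick lattices.

Choose points $1=h_0,\dots,h_r=e^{-\eta}h$ on this path such that $h_ih_{i+1}^{-1}$ and its inverse have norm at most 2. Choose $\beta_i\in GL_n(\mathbb Z)$ such that $b_i=h_i\beta_i$ is well conditioned. We may take $\beta_0=1$. We may also take $\beta_r=\gamma\beta$, because $e^{-\eta}g\beta$ is a reduced basis of a thick lattice. Then

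$$\beta_i^{-1}T=b_i^{-1}T\qquad\text{and}\qquad\beta_i^{-1}\beta_{i+1}=b_i^{-1}(h_ih_{i+1}^{-1})b_{i+1}.$$

The first expression is an integer tensor system with moderate entries. The second is a well-conditioned integer matrix. So the systems $\beta_i^{-1}T$ form a walk in $\mathcal G$ from $T$ to $\beta^{-1}T'$, and step 4 succeeds.

**Computational complexity.** By (R), there is an $E=2^{\mathrm{poly}(s)}$ such that $\|\eta\|\le E$ and all matrices to be reduced, together with their inverses, are bounded by $2^E$. It follows that the following are bounded by $2^{E^{O(1)}}$:

- the changes of basis to reduced bases;
- the Gram–Schmidt lengths and their inverses;
- the derivatives of the operations used, namely arithmetic, square roots, logarithms and the matrix exponential.

It therefore suffices to compute with $E^{O(1)}$ binary digits and to run LLL on rational approximations. Because of the slack in our definition, the resulting bases are reduced for the exact lattices. Step 4 uses exact integer arithmetic on a product of at most $2^{\mathrm{poly}(s)}$ moderate matrices. The total time is $2^{\mathrm{poly}(s)}$. ∎

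## 8 Recovering a Map into the Target

### 8.1 The Homology of $\overline WQ$

*Proof of Lemma 4.2.* Since $Y$ is 1-reduced, $Q_0$ is trivial and $\overline WQ$ is 1-reduced.

The quotient $\Gamma_jQ/\Gamma_{j+1}Q$ is the degree $j$ part of the free Lie ring on $GY^{\rm ab}$. Its Moore complex is free of polynomial rank and is concentrated in degrees $1,\dots,j(d-1)$. Filter that complex by its truncations to degrees at most $k$. By the Dold–Kan correspondence, $Q$ acquires a central series of bounded length with quotients of the form $K(\mathbb Z^r,k)$, $k\ge1$.

In each dimension, use Mal'cev coordinates adapted to this series. The nilpotency class is fixed, so conversion to and from Magnus expansions takes a bounded number of rounds of linear algebra and truncated multiplication. Thus all group operations, projections and lifts are polynomial-time.

Applying $\overline W$ gives a tower of bounded length of principal bundles $p\colon P'\to P$ with group $K(\pi,m)$, where $\pi=\mathbb Z^r$ and $m\ge2$. Such a $p$ is bijective below dimension $m$. Choose lifts of the $m$-simplices of $P$ in polynomial time, taking the degenerate lift for a degenerate simplex.

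Let $b$ be the $m$-cochain on $P'$ that measures the difference between a simplex and the chosen lift of its image. Then $\delta b$ is invariant under the group action, so it descends to a polynomial-time cocycle $\kappa$ on $P$. The pair $(p,b)$ is an isomorphism from $P'$ to the pullback in (P2). Its inverse is computed by lifting a simplex and correcting it by the group action. The lemma follows by induction from (P2). ∎

### 8.2 Compressing a Map by Horn Attachments

We prove Theorem D.1 by following Eilenberg's proof of the relative Hurewicz theorem and counting the horns that are filled.

Let $Z\supset Y$ be the reduced mapping cylinder of $\varphi$. It is 1-reduced, and $H_k(Z,Y)=0$ for $k\le d$. An *expansion of a pair* is a sequence of horn attachments, each made either to the larger member alone or, for a horn in the smaller member, to both. We attach only horns of dimension at least 3. This preserves 1-reducedness, and smaller horns already have degenerate fillers.

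**Lemma 8.1.** *Given an expansion $(Z',Y')$ of $(Z,Y)$ and a relative $k$-cycle $z$ with $k\le d$, one can compute in polynomial time a chain $w$ with $\partial w=z$ modulo $Y'$.*

*Proof.* Go through the attachments in reverse order. Those made to both members do not affect relative chains. Any other attachment adds a simplex $\tau$ and a free face of it. The simplex $\tau$ cannot occur in a relative cycle, and the free face is eliminated by subtracting a multiple of $\partial\tau$. Each step adds $O(1)$ bits to the coefficients. So we may assume that $z$ lies in $Z$.

Let $F\colon C_*(Z)\to C'$ be a polynomial-time chain equivalence to a finitely generated complex, with homotopy inverse $F'$ and $1-F'F=\partial h+h\partial$. It is obtained from the polynomial-time homology of $P$ and the deformation of the cylinder onto $P$. The linear system

$$\partial y=\partial z,\qquad \partial t=F(z-y),\qquad y\in C_k(Y),\ t\in C'_{k+1}$$

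is solvable because $H_k(Z,Y)=0$. Solve it and take $w=F't+h(z-y)$. ∎

A *Kan pair* is a Kan complex together with a Kan subcomplex.

**Lemma 8.2.** *Let $U\to U'$ be a fixed map of finite 1-reduced pairs, such that every map from $U$ to a 1-reduced Kan pair extends over $U'$. Then every map $U\to(Z',Y')$ extends over $U'$ after a fixed finite sequence of horn attachments.*

*Proof.* Infinitely many horn attachments turn $U$ into a 1-reduced Kan pair. The inclusion of $U$ into it extends over $U'$, and the image lies in a finite expansion of $U$. Carry out the same attachments on $(Z',Y')$. ∎

**Lemma 8.3.** *Fix $k\le d$. Given an expansion $(Z',Y')$ of $(Z,Y)$, a finite simplicial set $B$ of dimension at most $d+1$, and a simplicial map $f\colon B\to Z'$, one can compute in polynomial time a further expansion $(Z'',Y'')$ and a simplicial map $f'\colon B\to Z''$ such that:*

- *$f'$ is homotopic to $f$ and maps the $k$-skeleton of $B$ into $Y''$;*
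- *$f'=f$ on every simplex whose $k$-skeleton is mapped into $Y'$ by $f$.*

*Proof.* For $k\le1$ there is nothing to do. Let $k\ge2$. We keep the notation $(Z',Y')$ as the pair grows.

By induction, we may assume that $f$ maps the $(k-1)$-skeleton into $Y'$. Call a $k$-simplex of $Z'$ *relative* if its boundary lies in $Y'$. A *compression* of it is a simplicial homotopy, fixed on the boundary, to a simplex of $Y'$.

It suffices to compress one relative simplex $x\notin Y'$ in polynomial time. We then do so independently for the images of all $k$-simplices of $B$. The homotopy extends over each higher simplex with $O(1)$ horn attachments, and we keep it constant wherever it is constant on the boundary.

**Step 1.** *A linear identity.*

By Lemma 8.1, $x=\partial w$ modulo $Y'$. Apply the case $k-1$ to the inclusion of the simplicial set generated by $x$ and the simplices of $w$. This fixes $x$ and all simplices that lie in $Y'$. We obtain

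$$x=\sum_\tau w_\tau r_\tau,\qquad w_\tau\ge0,\qquad r_\tau=\pm\partial\tau, \tag{4}$$

in $C_k(Z',Y')$, where every $k$-face of every $\tau$ is relative. There are polynomially many terms, and the $w_\tau$ have polynomial bit-size.

**Step 2.** *Certificates for addition.*

In a 1-reduced pair, a relative simplex $a$ defines an element $[a]$ of the abelian group $\pi_k$ of the pair. There is a finite 1-reduced pair $U$ with three marked relative simplices and the following property: three relative simplices $a,b,e$ of a 1-reduced Kan pair extend to a map from $U$ exactly when $[e]=[a]+[b]$.

To construct $U$, start with a wedge of three copies of $(\Delta^k,\partial\Delta^k)$ with collapsed 1-skeleta. Expand it until $[e]-[a]-[b]$ is represented by a relative simplex, and adjoin a compression of that simplex. We call a map from $U$ a *certificate* for $[e]=[a]+[b]$.

A *null sum* for a chain $v$ consists of:

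- an expression $v=\sum_{i=1}^m\pm x_i$ in terms of relative simplices;
- relative simplices $p_0,\dots,p_m$, where $p_0$ and $p_m$ are the base point;
- certificates for $[p_i]=[p_{i-1}]\pm[x_i]$.

Null sums can be concatenated. Each of the following operations is always possible in a 1-reduced Kan pair and involves a configuration of bounded size. By Lemma 8.2, each costs $O(1)$ horn attachments.

- Construct a null sum for $r_\tau$. This is possible by the homotopy addition theorem.
- Exchange two adjacent terms of a null sum.
- Cancel two adjacent opposite terms.
- Obtain a compression of $x$ from a null sum with the single term $x$.

**Step 3.** *Large coefficients.*

Put $v_j=\sum_\tau\lfloor w_\tau/2^j\rfloor r_\tau$. By (4),

$$2^jv_j=x-\sum_\tau(w_\tau\bmod2^j)\,r_\tau .$$

Hence $\|v_j\|_1\le1+\sum_\tau\|r_\tau\|_1$, which is polynomially bounded. Moreover, $v_j-2v_{j+1}$ is a sum of some of the $r_\tau$, and $v_j=0$ once $j$ exceeds the bit-size of the $w_\tau$.

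Suppose we have a null sum for $v_{j+1}$ with $\|v_{j+1}\|_1$ terms. Concatenate it with itself and with null sums for the required $r_\tau$, then sort and cancel. Reusing existing certificates needs no new simplices. So polynomially many attachments give a null sum for $v_j$ with $\|v_j\|_1$ terms. After polynomially many rounds we reach $v_0=x$, and obtain a compression.

The recursion in $k$ has bounded depth, and each level makes polynomially many calls of polynomial size. The total time is polynomial. ∎

*Proof of Theorem D.1.* Apply Lemma 8.3 with $k=d$ to $X\to P\subset Z$. This gives a simplicial map $X\to Y'$ that represents a lift, where $Y'$ arises from $Y$ by a polynomial number $m$ of horn attachments of bounded dimension.

Using the fillers from Section 3.1, extend the natural map $Y\to\mathrm{Ex}\,Y$ over one attachment at a time, passing to the next iterate of $\mathrm{Ex}$ at each step. We obtain $Y'\to\mathrm{Ex}^{m+1}Y$. A simplex of bounded dimension in $\mathrm{Ex}^{m+1}Y$ is a table of $2^{O(m)}$ simplices of $Y$, so this takes exponential time. The adjoint of $X\to Y'\to\mathrm{Ex}^{m+1}Y$ is the required map $\mathrm{Sd}^{m+1}X\to Y$. ∎
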